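\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\adh}{\operatorname{adh}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\seq}{\operatorname{seq}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\rs}{\mathord{\upharpoonright}}

\begin{document}

\title[Sequential order of compact spaces]{Sequential order of compact spaces
and the problem of Arhangel'ski\u{\i} and Franklin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is consistent, relative to a large cardinal, that every compact Hausdorff
space of countable tightness is sequential of order at most two. Hence the
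existence of a compact Hausdorff sequential space of order greater than two,
a problem going back to 1968, is independent of ZFC.
\end{abstract}

\maketitle

\section{Introduction}

We use the language of filters as in Mynard's paper \cite{mynard}. Thus a
sequence is identified with the filter generated by its tails, and the
\emph{adherence} $\adh\mathcal{F}$ of a filter on a topological space $X$ is
the intersection of the closures of its members. For $A\subset X$, let
$\seq A$ be the set of limits of sequences in $A$, and let
\begin{equation*}
\seq^{0}A=A,\qquad \seq^{\alpha+1}A=\seq(\seq^{\alpha}A),
\end{equation*}
with unions at limit stages. The space is \emph{sequential} if there is an
ordinal $\alpha$ such that $\cl A=\seq^{\alpha}A$ for every $A$. The least such
$\alpha$, which is at most $\omega_{1}$, is the \emph{sequential order} of
$X$. The spaces of order at most $1$ are the \emph{Fr\'{e}chet} spaces. Every
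sequential space is \emph{countably tight}: each point of $\cl A$ is in the
closure of a countable subset of $A$. Regular spaces are assumed to be
Hausdorff.

Several of the product theorems of \cite{mynard} describe what is needed for a
product to be Fr\'{e}chet. Compactness of Fr\'{e}chet factors is not enough, as
Simon \cite{simon} showed, although it does make the product sequential. This
leads to an older question: how far from Fr\'{e}chet can a compact sequential
space be? When they introduced sequential order in 1968, Arhangel'ski\u{\i} and
Franklin \cite{AF} asked whether all orders occur among compact Hausdorff
spaces. Order $2$ occurs in ZFC, in the one-point compactification of the
$\Psi$-space of an infinite maximal almost disjoint family. Bashkirov
\cite{bashkirov} obtained orders up to $\omega_{1}$ from the Continuum
Hypothesis, and Dow \cite{dowMA} obtained order $4$ from Martin's Axiom.
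Whether ZFC gives any order greater than $2$ has remained open; see
\cite{dowOPIT}. In the other direction, Dow \cite{dowPFA} showed that the
Proper Forcing Axiom excludes compact scattered spaces of height greater than
$\omega$ in which sequential order and scattering height coincide. To our
knowledge, no countable bound for the order of all compact sequential spaces
was known to be consistent. We show that the smallest conceivable bound is.

\begin{theorem}
\label{th:main}
If the existence of a measurable cardinal $\kappa$ of Mitchell order
$\kappa^{++}$ is consistent with ZFC, then so is the following statement: in
every compact Hausdorff space $X$ of countable tightness,
\begin{equation*}
\cl A=\seq(\seq A)\quad\text{for every }A\subset X.
\end{equation*}
\end{theorem}

Together with Bashkirov's theorem, this shows that the existence of a compact
Hausdorff sequential space of order greater than $2$ is independent of ZFC,
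relative to the same cardinal. Theorem \ref{th:main} also contains a positive
answer to the Moore--Mr\'{o}wka problem, which asks whether compact Hausdorff
spaces of countable tightness are sequential. Such an answer was obtained by
Balogh \cite{balogh} from the Proper Forcing Axiom, and by Dow and Eisworth
\cite{DE} in a model of the Continuum Hypothesis. By the results quoted above,
orders greater than $2$ occur in both of these settings.

In Section \ref{sec:top}, the conclusion of Theorem \ref{th:main} is derived
from four combinatorial principles. In Section \ref{sec:forcing}, these are
forced by a ccc poset over a suitable model in which the Singular Cardinal
Hypothesis fails at $\aleph_{\omega}$. The large cardinal serves only to
produce that model. We do not know whether it can be avoided.

\section{Characterization of countable tightness in terms of sequences}
\label{sec:top}

This section contains the topological part of the proof, and uses no forcing.

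\subsection{Reflecting ultrafilters}

Throughout the paper, $\theta=\aleph_{\omega}$, and $(\kappa_{n})_{n<\omega}$
is an increasing sequence of uncountable regular cardinals below $\theta$. A
statement holds for \emph{almost every} $\delta<\theta^{+}$ if there is a closed
unbounded (club) subset of $\theta^{+}$ such that the statement holds for each
of its elements whose cofinality is one of the $\kappa_{n}$. We write
$B\subset^{\ast}A$, and say that $A$ \emph{almost contains} $B$, if
$B\setminus A$ is finite.

Let $\eta$ be an ordinal of uncountable cofinality. An \emph{$\eta$-family} is
a transfinite sequence $\mathbf{B}=(B_{\beta})_{\beta<\eta}$ of infinite subsets
of $\omega$. A set $A\subset\omega$ is \emph{large} for $\mathbf{B}$ if
$B_{\beta}\subset^{\ast}A$ for cofinally many $\beta<\eta$. We say that
$\mathbf{B}$ \emph{tends to} a free ultrafilter $\mathcal{U}$ on $\omega$ if
every large set belongs to $\mathcal{U}$. Equivalently, each member of
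$\mathcal{U}$ has infinite intersection with $B_{\beta}$ for all sufficiently
large $\beta<\eta$. A free ultrafilter $\mathcal{U}$ is \emph{reflecting} if,
whenever a $\theta^{+}$-family $\mathbf{B}$ tends to $\mathcal{U}$, its initial
segment $\mathbf{B}\rs\delta$ tends to $\mathcal{U}$ for almost every $\delta$.

The four principles are the following.

\begin{enumerate}
\item[(P1)] Every family of at most $\theta$ subsets of $\omega$ with the strong
finite intersection property has a pseudo-intersection.\footnote{The
\emph{strong finite intersection property} means that all finite intersections
are infinite. A \emph{pseudo-intersection} is an infinite set almost contained
in every member of the family.}

\item[(P2)] There is a map $\varphi$ assigning to each $A\subset\omega$ a family
$\varphi(A)$ of at most $\theta$ subsets of $\omega$, such that
\begin{equation*}
B\subset^{\ast}A\Longrightarrow\exists Y\in\varphi(B)\cap\varphi(A):\
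B\subset^{\ast}Y\subset^{\ast}A.
\end{equation*}

\item[(P3)] For every set of at most $\theta^{+}$ elements of
$\prod_{n}\kappa_{n}$, some element of $\prod_{n}\kappa_{n}$ eventually
dominates each of them.

\item[(P4)] If a $\theta^{+}$-family $\mathbf{B}$ tends to a free ultrafilter,
then for almost every $\delta$ there is a reflecting ultrafilter to which
$\mathbf{B}\rs\delta$ tends.
\end{enumerate}

Principle (P2) is the $\theta^{+}$-Freese--Nation property of Fuchino,
Koppelberg and Shelah \cite{FKS}. Whenever it is assumed, we fix a map
$\varphi$ that witnesses it. It enters only through the next lemma.

\begin{lemma}
\label{lem:tend}
Assume \textup{(P2)}. Let $\mathcal{U}$ be a free ultrafilter and let
$\mathbf{B}$ be a $\theta^{+}$-family such that
\begin{equation}
\alpha+\omega\leq\beta,\ \ Y\in\varphi(B_{\alpha}),\ \ B_{\beta}\subset^{\ast}Y
\ \Longrightarrow\ Y\in\mathcal{U}.  \label{eq:generic}
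\end{equation}
Then every set that is large for $\mathbf{B}$ almost contains a member of
$\mathcal{U}\cap\bigcup_{\alpha<\theta^{+}}\varphi(B_{\alpha})$. In particular,
$\mathbf{B}$ tends to $\mathcal{U}$.
\end{lemma}

\begin{proof}
Let $A$ be large. For each of the $\theta^{+}$ indices $\beta$ with
$B_{\beta}\subset^{\ast}A$, choose
$Y_{\beta}\in\varphi(B_{\beta})\cap\varphi(A)$ with
$B_{\beta}\subset^{\ast}Y_{\beta}\subset^{\ast}A$. Since
$|\varphi(A)|\leq\theta$, one set $Y$ is chosen $\theta^{+}$ times. Thus
$Y=Y_{\alpha}=Y_{\beta}$ for some $\alpha$ and $\beta$ with
$\alpha+\omega\leq\beta$, and $Y\in\mathcal{U}$ by \eqref{eq:generic}.
\end{proof}

\subsection{Sequential compactness}

If $f:\omega\rightarrow X$ and $T\subset\omega$ is infinite, $f\rs T$ denotes
the corresponding subsequence. The following lemma holds in ZFC. It is a
version of the free sequence argument behind \v{S}apirovski\u{\i}'s theorem on
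$\pi$-character and Juh\'{a}sz's results on $G_{\delta}$-sets in countably tight
compact spaces \cite{sapirovskii}, \cite{juhasz}.

\begin{lemma}
\label{lem:free}
Let $X$ be a compact Hausdorff space of countable tightness, let
$f:\omega\rightarrow X$, and let $T\subset\omega$ be infinite. There are an
infinite $T'\subset T$ and a nonempty countable family $\mathcal{B}$ of infinite
subsets of $T$ such that $f^{-1}(O)$ almost contains a member of $\mathcal{B}$
whenever $O$ is open and meets $\adh(f\rs T')$.
\end{lemma}

\begin{proof}
Suppose not. For $\xi<\omega_{1}$, we construct $\subset^{\ast}$-decreasing
infinite sets $T_{\xi}\subset T$ and disjoint closed sets
$W_{\xi},K_{\xi}\subset X$ such that $T_{\xi+1}\subset f^{-1}(W_{\xi})$ and all
the sets
\begin{equation}
T_{\eta}\cap\bigcap_{\zeta\in b}f^{-1}(K_{\zeta}),\qquad
b\subset[\eta,\omega_{1})\text{ finite},  \label{eq:free}
\end{equation}
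are infinite. Let $T_{0}=T$, and take pseudo-intersections inside $T$ at limit
stages. Once $T_{\xi}$ is defined, let $\mathcal{B}$ consist of the sets
\eqref{eq:free} with $\eta\leq\xi$ and $b\subset[\eta,\xi)$. The conclusion
fails for $T_{\xi}$ and $\mathcal{B}$, so some $z\in\adh(f\rs T_{\xi})$ has an
open neighborhood $O$ such that $f^{-1}(O)$ almost contains no member of
$\mathcal{B}$. Let $K_{\xi}=X\setminus O$, let $W_{\xi}\subset O$ be a closed
neighborhood of $z$, and let $T_{\xi+1}=T_{\xi}\cap f^{-1}(W_{\xi})$.

By compactness, there are points
$z_{\eta}\in\adh(f\rs T_{\eta})\cap\bigcap_{\zeta\geq\eta}K_{\zeta}$. We have
$z_{\eta}\in K_{\xi}$ for $\eta\leq\xi$ and $z_{\eta}\in W_{\xi}$ for
$\eta>\xi$. Take a point of $\bigcap_{\xi}\cl\{z_{\eta}:\eta>\xi\}$. It belongs
to every $W_{\xi}$, hence to no $K_{\xi}$. Therefore it is not in the closure of
any countable subset of $\{z_{\eta}:\eta<\omega_{1}\}$, a contradiction.
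\end{proof}

\begin{proposition}
\label{pro:seqcompact}
Assume \textup{(P1)}, \textup{(P2)} and \textup{(P4)}. Every compact Hausdorff
space $X$ of countable tightness is sequentially compact.
\end{proposition}

\begin{proof}
Let $f:\omega\rightarrow X$. We define $\subset^{\ast}$-decreasing infinite sets
$T_{\xi}$ and countable families $\mathcal{B}_{\xi}$, for $\xi<\theta^{+}$. Let
$T_{0}=\omega$, and use (P1) at limit stages. Given $T_{\xi}$, let
$T'\subset T_{\xi}$ and $\mathcal{B}_{\xi}$ be provided by Lemma \ref{lem:free}.
Applying (P1) inside a free ultrafilter that contains $T'$, choose an infinite
$T_{\xi+1}\subset T'$ which is almost contained in $Y$ or in
$\omega\setminus Y$, for each $Y\in\bigcup_{B\in\mathcal{B}_{\xi}}\varphi(B)$.

Let $\mathcal{V}$ be a free ultrafilter containing every $T_{\xi}$, and define a
$\theta^{+}$-family $\mathbf{B}$ by enumerating $\mathcal{B}_{\xi}$ as
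$\{B_{\omega\cdot\xi+n}:n<\omega\}$. If $B\in\mathcal{B}_{\xi}$ and
$Y\in\varphi(B)\setminus\mathcal{V}$, then $Y$ has finite intersection with
$T_{\xi+1}$, hence with every member of $\mathcal{B}_{\eta}$ for $\eta>\xi$. By
Lemma \ref{lem:tend}, $\mathbf{B}$ tends to $\mathcal{V}$. By (P4), there is
$\delta=\omega\cdot\delta<\theta^{+}$ such that $\mathbf{B}\rs\delta$ tends to
an ultrafilter $\mathcal{U}$.

If an open set $O$ meets $\adh(f\rs T_{\delta})$, then it meets
$\adh(f\rs T_{\xi+1})$ for every $\xi<\delta$. Hence $f^{-1}(O)$ almost contains
a member of each $\mathcal{B}_{\xi}$ with $\xi<\delta$, and so
$f^{-1}(O)\in\mathcal{U}$. Two such open sets cannot be disjoint. Consequently
$\adh(f\rs T_{\delta})$ is a singleton, and $f\rs T_{\delta}$ converges by
compactness.
\end{proof}

\subsection{Main characterization}

For the next result, compactness is not needed, and sets can be replaced by
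countably based filters.

\begin{theorem}
\label{th:two}
Assume \textup{(P1)--(P4)}. Let $X$ be a regular, sequentially compact space of
countable tightness, let $\mathcal{H}$ be a countably based filter on $X$, and
let $x\in\adh\mathcal{H}$. Then there is a sequence converging to $x$, each term
of which is the limit of a sequence finer than $\mathcal{H}$.
\end{theorem}

\begin{proof}
Let $(H_{k})$ be a decreasing base of $\mathcal{H}$. Partition $\omega$ into
infinite sets $N_{k}$, and let $R_{k}=\bigcup_{i\geq k}N_{i}$. By countable
tightness, there is $f:\omega\rightarrow X$ with $f(N_{k})\subset H_{k}$ and
$x\in\cl f(N_{k})$ for each $k$. Call a free ultrafilter on $\omega$
\emph{suitable} if it contains every $R_{k}$, and contains $f^{-1}(O)$ for every
neighborhood $O$ of $x$. These sets have the strong finite intersection
property, so suitable ultrafilters exist.

To a suitable ultrafilter $\mathcal{U}$ we attach a $\theta^{+}$-family
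$\mathbf{B}$ and points $y_{\beta}$, by recursion. By (P1), the sets $R_{k}$ and
the sets
\begin{equation*}
\omega\setminus Y,\qquad
Y\in\Big(\bigcup_{\alpha<\beta}\varphi(B_{\alpha})\Big)\setminus\mathcal{U},
\end{equation*}
have a common pseudo-intersection $B_{\beta}$. By sequential compactness, we may
shrink it so that $f\rs B_{\beta}$ converges, say to $y_{\beta}$. Each sequence
$f\rs B_{\beta}$ is finer than $\mathcal{H}$. Condition \eqref{eq:generic}
holds, so $\mathbf{B}$ tends to $\mathcal{U}$. Moreover,
\begin{equation}
\text{the transfinite sequence }(y_{\beta})_{\beta<\theta^{+}}
\text{ converges to }x.  \label{eq:conv}
\end{equation}
Otherwise, by regularity, some closed neighborhood $W$ of $x$ would miss
cofinally many $y_{\beta}$. Then $f^{-1}(X\setminus W)$ would be large for
$\mathbf{B}$, although $f^{-1}(W)\in\mathcal{U}$.

We first show that \emph{some suitable ultrafilter is reflecting}. Perform the
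construction for an arbitrary suitable ultrafilter. By \eqref{eq:conv} and
countable tightness, for each $\alpha<\theta^{+}$ there is $\alpha'<\theta^{+}$
with $x\in\cl\{y_{\beta}:\alpha\leq\beta<\alpha'\}$. By (P4), there is $\delta$
closed under $\alpha\mapsto\alpha'$ such that $\mathbf{B}\rs\delta$ tends to a
reflecting ultrafilter. Every open neighborhood $O$ of $x$ contains $y_{\beta}$
for cofinally many $\beta<\delta$, so $f^{-1}(O)$ is large for
$\mathbf{B}\rs\delta$. So is each $R_{k}$. This reflecting ultrafilter is
therefore suitable.

Now let $\mathcal{U}$ be suitable and reflecting, and let $\mathbf{B}$ and
$(y_{\beta})$ be attached to $\mathcal{U}$. The family
\begin{equation*}
\mathcal{Y}=\mathcal{U}\cap\bigcup_{\alpha<\theta^{+}}\varphi(B_{\alpha})
\end{equation*}
has at most $\theta^{+}$ members. For each $n$, choose $\delta_{n}<\theta^{+}$
of cofinality $\kappa_{n}$ such that $\mathbf{B}\rs\delta_{n}$ tends to
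$\mathcal{U}$. For $Y\in\mathcal{Y}$, choose $g_{Y}(n)<\delta_{n}$ such that
$B_{\beta}\cap Y$ is infinite whenever $g_{Y}(n)\leq\beta<\delta_{n}$. By (P3),
some $g\in\prod_{n}\delta_{n}$ eventually dominates every $g_{Y}$.

Let $O$ be an open neighborhood of $x$. By \eqref{eq:conv}, $f^{-1}(O)$ is large
for $\mathbf{B}$. By Lemma \ref{lem:tend}, it almost contains some
$Y\in\mathcal{Y}$. For all but finitely many $n$, the set $B_{g(n)}\cap Y$ is
infinite, so $B_{g(n)}\cap f^{-1}(O)$ is infinite and $y_{g(n)}\in\cl O$. By
regularity, $(y_{g(n)})_{n<\omega}$ converges to $x$.
\end{proof}

\begin{corollary}
\label{cor:char}
Assume \textup{(P1)--(P4)}. For a compact Hausdorff space $X$, the following
conditions are equivalent:

\begin{enumerate}
\item $X$ is countably tight;

\item every adherent point of a countably based filter $\mathcal{H}$ on $X$ is
the limit of a sequence of limits of sequences finer than $\mathcal{H}$;

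\item $\cl A=\seq(\seq A)$ for every $A\subset X$;

\item $X$ is sequential.
\end{enumerate}
\end{corollary}

\begin{proof}
$(1\Longrightarrow2)$ follows from Proposition \ref{pro:seqcompact} and Theorem
\ref{th:two}. For $(2\Longrightarrow3)$, take the principal filter of $A$. The
implications $(3\Longrightarrow4)$ and $(4\Longrightarrow1)$ hold in every
space.
\end{proof}

\section{Consistency of the four principles}
\label{sec:forcing}

Let $\lambda=\theta^{++}$. Magidor \cite{magidor} constructed a model in which
$\theta$ is a strong limit and $2^{\theta}=\lambda$. Gitik \cite{gitik}, using
work of Woodin, reduced the hypothesis to a measurable cardinal $\kappa$ of
Mitchell order $\kappa^{++}$. Theorem \ref{th:main} is therefore a consequence
of Corollary \ref{cor:char} and of the following result.

\begin{theorem}
\label{th:model}
If $\theta=\aleph_{\omega}$ is a strong limit and $2^{\theta}=\lambda$, then
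\textup{(P1)--(P4)} hold in a forcing extension, for some sequence
$(\kappa_{n})$.
\end{theorem}

Jensen's forcing for $\square_{\theta^{+}}$ adds no sequence of ordinals of
length $\theta^{+}$ (see \cite{CFM}), and so preserves the hypothesis. Hence we
may assume that the ground model $V$ contains a sequence $(C_{\xi})$, indexed by
the limit ordinals $\xi<\lambda$, such that $C_{\xi}$ is club in $\xi$, its order
type $\otp C_{\xi}$ is at most $\theta^{+}$, and $C_{\xi}=C_{\eta}\cap\xi$
whenever $\xi$ is a limit point of $C_{\eta}$.

We use three facts from Shelah's pcf theory for the set
$\{\aleph_{n}:0<n<\omega\}$ (see \cite{AM}). Its largest possible cofinality is
$2^{\theta}=\lambda$, so that the ideal $J_{<\lambda}$ is proper. Its product is
$\lambda$-directed modulo $J_{<\lambda}$. Finally, $J_{<\lambda}$ is generated
by the finite sets together with one further set, the generator for
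$\theta^{+}$. The complement of this generator is thus infinite. Let
$(\kappa_{n})$ enumerate its elements above $2^{\aleph_{0}}$. Then (P3) holds in
$V$, and
\begin{equation}
\kappa_{0}>(2^{\aleph_{0}})^{V}.  \label{eq:kappa}
\end{equation}

\subsection{The forcing}

The poset is a form of the usual finite support iteration that adds
pseudo-intersections to all families of size $\theta$. We describe it
explicitly, because we need to restrict conditions to sets that do not give
complete suborders. All the definitions below that do not mention the generic
filter are made in $V$.

A \emph{condition} $p$ is a function with finite domain $\dom p\subset\lambda$
and with values $p(\alpha)=(\sigma_{\alpha}^{p},F_{\alpha}^{p})$, where the
\emph{stem} $\sigma_{\alpha}^{p}$ belongs to $2^{<\omega}$ and $F_{\alpha}^{p}$
is a finite subset of $\theta$. Let $P$ be the set of conditions, and let
\begin{equation*}
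\supp p=\dom p\cup\{(\alpha,\zeta):\alpha\in\dom p,\ \zeta\in F_{\alpha}^{p}\}.
\end{equation*}
A \emph{code} is a countable set $a\subset\omega\times P$. Its support $\supp a$
is the union of the supports of the conditions occurring in it. Since
$\lambda^{\theta}=\lambda$, we can fix codes $e_{\alpha,\zeta}$, for
$\alpha<\lambda$ and $\zeta<\theta$, such that the conditions occurring in
$e_{\alpha,\zeta}$ have domain included in $\alpha$, and every $\theta$-sequence
of codes is equal to $(e_{\alpha,\zeta})_{\zeta<\theta}$ for some $\alpha$.

By recursion on $\max\dom p$, declare that $q\leq p$ if $\dom p\subset\dom q$
and, for every $\alpha\in\dom p$,

\begin{itemize}
\item $\sigma_{\alpha}^{p}\subset\sigma_{\alpha}^{q}$ and
$F_{\alpha}^{p}\subset F_{\alpha}^{q}$;

\item if $\zeta\in F_{\alpha}^{p}$, $k\geq|\sigma_{\alpha}^{p}|$ and
$\sigma_{\alpha}^{q}(k)=1$, then $q\leq r$ for some $r$ with
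$(k,r)\in e_{\alpha,\zeta}$.
\end{itemize}

Finitely many conditions \emph{agree} if any two of them have the same stem at
each common coordinate. Their \emph{union}, obtained by keeping the stems and
taking the unions of the sets $F_{\alpha}$, then extends each of them.

A set $S\subset\lambda\cup(\lambda\times\theta)$ is \emph{saturated} if
$(\alpha,\zeta)\in S$ implies $\alpha\in S$ and
$\supp e_{\alpha,\zeta}\subset S$. In this case, $p|S$ is the condition obtained
from $p$ by deleting the coordinates $\alpha\notin S$, and deleting from each
remaining $F_{\alpha}^{p}$ those $\zeta$ with $(\alpha,\zeta)\notin S$. The least
saturated set containing $Z$ is denoted by $\langle Z\rangle$. This operation
commutes with unions and preserves countability.

A set $I\subset\lambda$ is \emph{full} if $\widehat{I}=I\cup(I\times\theta)$ is
saturated. Then $p|\widehat{I}$ is the ordinary restriction $p\rs I$, and we let
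$P_{I}=\{p\in P:\dom p\subset I\}$. Ordinals $\alpha\leq\lambda$ are full, and so
are unions of full sets. The least full set $I_{\alpha}$ having $\alpha$ as an
element is of size at most $\theta$.

\begin{lemma}
\label{lem:poset}
\begin{enumerate}
\item The relation $\leq$ is transitive, and $P$ is ccc.

\item If $S$ is saturated and $q\leq p$, then $q|S\leq p|S$.

\item If $I$ is full, $r\in P_{I}$ and $r\leq p\rs I$, then
$r\cup p\rs(\lambda\setminus I)$ extends both $r$ and $p$. Hence $P_{I}$ is a
complete suborder of $P$, and $p\mapsto p\rs I$ is a projection onto it.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $q'\leq q\leq p$, and argue by induction on $\max\dom p$. Suppose that
$\zeta\in F_{\alpha}^{p}$, $k\geq|\sigma_{\alpha}^{p}|$ and
$\sigma_{\alpha}^{q'}(k)=1$. If $k\geq|\sigma_{\alpha}^{q}|$, the required $r$ is
given by $q'\leq q$. Otherwise $q\leq r$ for some $(k,r)\in e_{\alpha,\zeta}$,
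and $q'\leq r$ by induction. By the $\Delta$-system lemma, every uncountable set
of conditions contains two that agree, so $P$ is ccc.

(2) Use the same induction. If $(\alpha,\zeta)\in S\cap\supp p$,
$(k,r)\in e_{\alpha,\zeta}$ and $q\leq r$, then $\supp r\subset S$, and so
$q|S\leq r|S=r$.

(3) The union extends $r$. By transitivity, it meets the requirements for
extending $p$ at the coordinates in $I$. At the other coordinates it coincides
with $p$.
\end{proof}

Let $G$ be $P$-generic over $V$. For a code $a$, let
\begin{equation*}
a[G]=\{k:(k,r)\in a\text{ for some }r\in G\}.
\end{equation*}
Since $P$ is ccc, cardinals and cofinalities are preserved, and every
transfinite sequence of subsets of $\omega$ in $V[G]$ is given by a sequence of
codes in $V$. If $I$ is full, a subset of $\omega$ in $V[G\cap P_{I}]$ has a code
that uses only conditions from $P_{I}$.

\begin{lemma}
\label{lem:P1P3}
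\textup{(P1)} and \textup{(P3)} hold in $V[G]$.
\end{lemma}

\begin{proof}
A nonempty family as in (P1) has the form
$\{e_{\alpha,\zeta}[G]:\zeta<\theta\}$ for some $\alpha$. Let $B$ be the set of
all $k$ such that $\sigma_{\alpha}^{q}(k)=1$ for some $q\in G$. For each $\zeta$,
some $p\in G$ has $\zeta\in F_{\alpha}^{p}$, and then
$B\setminus|\sigma_{\alpha}^{p}|\subset e_{\alpha,\zeta}[G]$.

To see that $B$ is infinite, let $p$ force the strong finite intersection
property, with $\alpha\in\dom p$. For arbitrarily large
$k\geq|\sigma_{\alpha}^{p}|$, there are $q\leq p$ and pairs
$(k,r_{\zeta})\in e_{\alpha,\zeta}$ such that $q\leq r_{\zeta}$ for all
$\zeta\in F_{\alpha}^{p}$. Then $q\rs\alpha\leq r_{\zeta}$ as well. In
$q\rs\alpha\cup p\rs(\lambda\setminus\alpha)$, prolong the stem at $\alpha$ by
zeros followed by a one in position $k$. The resulting condition extends $p$ and
forces $k\in B$.

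A name for an element of $\prod_{n}\kappa_{n}$ has only countably many possible
values at each $n$, and so is bounded by an element of $\prod_{n}\kappa_{n}$ in
$V$. Applying this to a sequence of $\theta^{+}$ names shows that (P3) is
preserved.
\end{proof}

\subsection{Interpolation}

The next lemma is an analogue of the theorem of \cite{FKS} that
$\mathcal{P}(\omega)$ has the weak Freese--Nation property in the Cohen model.
For (P4), we also need to know where the interpolants come from.

For $\alpha<\lambda$, let
\begin{equation*}
\mathcal{Z}_{\alpha}=\{s:s\subset\lambda\cap\langle\{t\}\rangle
\text{ for some }t\in\widehat{I_{\alpha}}\}.
\end{equation*}
For a code $a$, let $\mathcal{Z}(a)$ be the family of finite unions of members
of
\begin{equation}
\mathcal{P}(\lambda\cap\langle\supp a\rangle)\ \cup
\bigcup_{\alpha\in\lambda\cap\supp a}\mathcal{Z}_{\alpha}.  \label{eq:pieces}
\end{equation}
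In $V$, the families $\mathcal{Z}_{\alpha}$ and $\mathcal{Z}(a)$ consist of
countable sets, are closed under subsets, and have size at most $\theta$.

For a countable $s\subset\lambda$ in $V$, let
$\st_{s}q=(\sigma_{\alpha}^{q})_{\alpha\in s\cap\dom q}$. An \emph{$s$-table} is
a subset $D\in V$ of the countable set $\omega\times\{\st_{s}q:q\in P\}$. There
are fewer than $\theta$ such tables, and each defines a subset of $\omega$ in
$V[G]$:
\begin{equation*}
Y(s,D)=\{k:\exists r\in G\ \forall q\leq r,\ (k,\st_{s}q)\in D\}.
\end{equation*}

\begin{lemma}
\label{lem:interpolation}
If $a$ and $b$ are codes and $a[G]\cap b[G]$ is finite, then there are
$s\in\mathcal{Z}(a)\cap\mathcal{Z}(b)$ and an $s$-table $D$ such that
\begin{equation*}
b[G]\subset^{\ast}Y(s,D)\subset\omega\setminus a[G].
\end{equation*}
Consequently, \textup{(P2)} holds in $V[G]$.
\end{lemma}

\begin{proof}
Deleting from $b$ the pairs $(k,r)$ with $k$ below a fixed integer can only
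shrink $\mathcal{Z}(b)$. Hence we may assume that some $p\in G$ forces the two
sets to be disjoint. Thus
\begin{equation}
(k,r)\in a,\ (k,r')\in b\ \Longrightarrow\
p,r,r'\text{ have no common extension}.  \label{eq:incompatible}
\end{equation}
Let $I_{a}=\bigcup\{I_{\alpha}:\alpha\in\lambda\cap\supp a\}$, and define $I_{b}$
in the same way. By parts (2) and (3) of Lemma \ref{lem:poset},
\eqref{eq:incompatible} remains true if $p$ is replaced by
$p\rs(I_{a}\cup I_{b})$. Make this replacement, and let $p_{a}=p\rs I_{a}$ and
$p_{b}=p\rs I_{b}$. Every common extension of $p_{a}$ and $p_{b}$ extends $p$.
Let
\begin{equation*}
S_{a}=\langle\supp a\cup\supp p_{a}\rangle,\qquad
S_{b}=\langle\supp b\cup\supp p_{b}\rangle,\qquad
s=\lambda\cap S_{a}\cap S_{b}.
\end{equation*}
As $\supp p_{a}$ is a finite subset of $\widehat{I_{a}}$, we have
$s\in\mathcal{Z}(a)$. Likewise $s\in\mathcal{Z}(b)$. Let
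\begin{equation*}
D=\{(k,\st_{s}q):q\leq p_{b}\text{ and }q\leq r'
\text{ for some }(k,r')\in b\}.
\end{equation*}

If $(k,r')\in b$ and $r'\in G$, then a common extension of $p_{b}$ and $r'$ in
$G$ witnesses that $k\in Y(s,D)$. Hence $b[G]\subset Y(s,D)$.

Suppose that $k\in Y(s,D)\cap a[G]$. There are then $(k,r)\in a$ and $q\in G$
with $q\leq p_{a}$, $q\leq r$ and $(k,\st_{s}q)\in D$. By the definition of $D$,
there are $(k,r')\in b$ and $q'$ with $q'\leq p_{b}$, $q'\leq r'$ and
$\st_{s}q'=\st_{s}q$. By Lemma \ref{lem:poset}(2), $q|S_{a}$ extends $p_{a}$ and
$r$, while $q'|S_{b}$ extends $p_{b}$ and $r'$. The common coordinates of
$q|S_{a}$ and $q'|S_{b}$ lie in $s$, so these two conditions agree. Their union
contradicts \eqref{eq:incompatible}.

For (P2), choose for each $A\subset\omega$ a code $b$ for $A$ and a code $a$ for
$\omega\setminus A$. Let $\varphi(A)$ consist of the sets $Y(s,D)$, where
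$s\in\mathcal{Z}(a)\cup\mathcal{Z}(b)$ and $D$ is an $s$-table.
\end{proof}

\subsection{Reflection}

The iteration has length $\theta^{++}$, but we now rearrange it into
$\theta^{+}$ layers. In $V$, fix a bijection $\pi$ from the set of countable
subsets of $\lambda$ onto $\lambda$, and injections
$h_{\xi}:\xi\rightarrow\theta^{+}$ for $\xi<\lambda$. Let $Z_{\alpha}$ be the
closure of $\pi[\mathcal{Z}_{\alpha}]$ in the order topology of $\lambda$, and
let
\begin{equation*}
\ell(\alpha)=\sup\big(\{h_{\xi}(\eta):\eta,\xi\in Z_{\alpha},\ \eta<\xi\}
\cup\{\otp C_{\xi}:\xi\text{ is a limit point of }Z_{\alpha}\}\big).
\end{equation*}
The set $Z_{\alpha}$ has size at most $\theta$. Its limit points $\xi$ therefore
have cofinality below $\theta^{+}$, so that $\otp C_{\xi}<\theta^{+}$. Hence
$\ell(\alpha)<\theta^{+}$. If $\beta\in I_{\alpha}$, then
$Z_{\beta}\subset Z_{\alpha}$ and $\ell(\beta)\leq\ell(\alpha)$. It follows that
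the sets
\begin{equation*}
\Lambda_{\delta}=\{\alpha<\lambda:\ell(\alpha)<\delta\},\qquad
\delta<\theta^{+},
\end{equation*}
are full. Let $V^{\delta}=V[G\cap P_{\Lambda_{\delta}}]$. These models increase
with $\delta$, and every subset of $\omega$ in $V[G]$ belongs to one of them. By
(P1), $V[G]$ has more than $\theta$ subsets of $\omega$, so we can fix
$\delta_{0}<\theta^{+}$ such that $V^{\delta_{0}}$ has at least $\theta$ of them.

In what follows, ultrafilters belong to $V[G]$. We say that an $\eta$-family
\emph{tends to $\mathcal{U}$ in $V^{\delta}$} if it belongs to $V^{\delta}$ and
each of its large sets that belongs to $V^{\delta}$ is a member of
$\mathcal{U}$.

\begin{lemma}
\label{lem:reflection}
If a $\theta^{+}$-family $\mathbf{B}\in V[G]$ tends to a free ultrafilter
$\mathcal{U}$, then $\mathbf{B}\rs\delta$ tends to $\mathcal{U}$ in $V^{\delta}$
for almost every $\delta$.
\end{lemma}

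\begin{proof}
Let $(b_{\beta})_{\beta<\theta^{+}}\in V$ be a sequence of codes for
$\mathbf{B}$. Choose $\xi^{\ast}<\lambda$ such that
$\pi[\mathcal{Z}(b_{\beta})]\subset\xi^{\ast}$ for every $\beta$. In $V$, take a
continuous increasing chain $(M_{\gamma})_{\gamma<\theta^{+}}$ of elementary
submodels of a sufficiently large $H(\chi)$, each of size $\theta$, with
$\theta\cup\gamma\subset M_{\gamma}$. We require $M_{0}$ to contain
$\xi^{\ast}$, $\pi$, $\ell$, and the sequences $(e_{\alpha,\zeta})$, $(C_{\xi})$,
$(h_{\xi})$ and $(b_{\beta})$. Every element of $M_{\gamma}$ of size at most
$\theta$ is a subset of $M_{\gamma}$.

For each $\gamma$, there are at most $\theta$ sets $Y(s,D)$ with
$s\in M_{\gamma}$, and those not in $\mathcal{U}$ are not large for
$\mathbf{B}$. Hence, in $V[G]$, we can choose $j(\gamma)<\theta^{+}$ such that
\begin{equation}
s\in M_{\gamma},\ \ \beta\geq j(\gamma),\ \ B_{\beta}\subset^{\ast}Y(s,D)
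\ \Longrightarrow\ Y(s,D)\in\mathcal{U}.  \label{eq:j}
\end{equation}
Almost every $\delta$ is closed under $j$ and satisfies
$M_{\delta}\cap\theta^{+}=\delta$. Fix such a $\delta$, with
$\cf\delta\geq\kappa_{0}$, and write $M=M_{\delta}$. If $\beta<\delta$, then
$\supp b_{\beta}\subset M$ and $\mathcal{Z}(b_{\beta})\subset M$. Since
$\ell\in M$, we have $M\cap\lambda\subset\Lambda_{\delta}$. Therefore
$\mathbf{B}\rs\delta\in V^{\delta}$.

\smallskip
\emph{Claim. For every $\alpha\in\Lambda_{\delta}$ there is $\gamma<\delta$ such
that $Z_{\alpha}\cap M\cap\xi^{\ast}\subset M_{\gamma}$.}
\smallskip

We may assume that this intersection is nonempty. Its supremum $\xi$ belongs to
$Z_{\alpha}$, and $\xi\leq\xi^{\ast}$. Suppose that $\xi\notin M$. Then $\xi$ is a
limit point of both $Z_{\alpha}$ and $M\cap\lambda$. Let $\eta\leq\xi^{\ast}$ be
the least ordinal of $M$ above $\xi$, so that $\sup(M\cap\eta)=\xi<\eta$. The
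ordinal $\eta$ is a limit. Its cofinality is $\theta^{+}$, since otherwise $M$
would include a cofinal subset of $\eta$. Let $c:\theta^{+}\rightarrow C_{\eta}$
be the increasing enumeration. By elementarity, $c[\delta]=M\cap C_{\eta}$ is
cofinal in $M\cap\eta$. Thus $\xi=c(\delta)$ is a limit point of $C_{\eta}$, and
\begin{equation*}
\delta=\otp(C_{\eta}\cap\xi)=\otp C_{\xi}\leq\ell(\alpha)<\delta,
\end{equation*}
which is absurd. Hence $\xi\in M$. Choose $\gamma<\delta$ with
$\xi,\ell(\alpha)\in M_{\gamma}$. The set
$\{\xi\}\cup\{\nu<\xi:h_{\xi}(\nu)\leq\ell(\alpha)\}$ is an element of
$M_{\gamma}$ of size at most $\theta$, hence a subset of $M_{\gamma}$. It includes
$Z_{\alpha}\cap(\xi+1)$, which proves the Claim.

\smallskip
Now let $A\in V^{\delta}$ be large for $\mathbf{B}\rs\delta$, and let $a$ be a
code for $\omega\setminus A$ with $\lambda\cap\supp a\subset\Lambda_{\delta}$.
Consider
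\begin{equation*}
\mathcal{S}=\mathcal{Z}(a)\cap\bigcup_{\beta<\delta}\mathcal{Z}(b_{\beta}).
\end{equation*}
We have $\mathcal{S}\subset M$ and $\pi[\mathcal{S}]\subset M\cap\xi^{\ast}$.
Since $\mathcal{S}$ is closed under subsets in $V$, each of its members is a
finite union of members of $\mathcal{S}$ that lie in the family
\eqref{eq:pieces}. By \eqref{eq:kappa}, the first term of \eqref{eq:pieces} has
size less than $\cf\delta$. The Claim applies to each of the countably many
other terms. It follows that $\mathcal{S}\subset M_{\gamma}$ for a single
$\gamma<\delta$.

Choose $\beta$ with $j(\gamma)\leq\beta<\delta$ and $B_{\beta}\subset^{\ast}A$.
Lemma \ref{lem:interpolation}, applied to $a$ and $b_{\beta}$, gives
$s\in\mathcal{S}$ and $D$ with $B_{\beta}\subset^{\ast}Y(s,D)\subset A$. By
\eqref{eq:j}, $A\in\mathcal{U}$.
\end{proof}

It remains to deal with the large sets that are not in $V^{\delta}$. For a free
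ultrafilter $\mathcal{U}$, let $\mathcal{L}_{\delta}(\mathcal{U})$ consist of
all subsets of $\omega$ in $V[G]$ that are large for some family, of any length
of uncountable cofinality, tending to $\mathcal{U}$ in $V^{\delta}$. This
collection depends only on $\delta$ and $\mathcal{U}\cap V^{\delta}$. Constant
$\omega_{1}$-families show that
\begin{equation}
\mathcal{U}\cap V^{\delta}\subset\mathcal{L}_{\delta}(\mathcal{U}).
\label{eq:trace}
\end{equation}

The following lemma is a variant of the familiar fact that forcing with
property K does not separate Luzin-type gaps. Dow and Hart \cite{DH} used that
fact to lift converging $\omega_{1}$-sequences from an intermediate model.

\begin{lemma}
\label{lem:luzin}
If $\delta_{0}\leq\delta<\theta^{+}$, then $\mathcal{L}_{\delta}(\mathcal{U})$
has the strong finite intersection property.
\end{lemma}

\begin{proof}
For $i<m$, let $A_{i}$ be large for a family $(B_{\beta}^{i})_{\beta<\eta_{i}}$
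that tends to $\mathcal{U}$ in $V^{\delta}$. Suppose that $\bigcap_{i<m}A_{i}$ is
finite. As $\cf\eta_{i}>\omega$, there is an integer $n$ such that
$\bigcap_{i<m}A_{i}\subset n$ and each set
$S_{i}=\{\beta:B_{\beta}^{i}\setminus n\subset A_{i}\}$ is cofinal in $\eta_{i}$.
Then
\begin{equation}
\bigcap_{i<m}\ \bigcup_{\beta\in S_{i}}B_{\beta}^{i}\subset n.
\label{eq:separated}
\end{equation}

Write $I=\Lambda_{\delta}$. There is a full set $J$ of size at most $\theta$ such
that the sets $A_{i}$, and hence the sets $S_{i}$, belong to
$V[G\cap P_{I\cup J}]$. This model is a generic extension of $V^{\delta}$ by the
quotient
\begin{equation*}
Q=\{p\in P_{I\cup J}:p\rs I\in G\}.
\end{equation*}
Finitely many members of $Q$ that agree outside $I$ have a common extension in
$Q$: extend their restrictions to $I$ inside $G\cap P_{I}$, take the union of the
remaining parts, and use Lemma \ref{lem:poset}(3). In $V^{\delta}$ we have
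$|J|\leq2^{\aleph_{0}}$, so the product of $J$ copies of the discrete space
$2^{<\omega}$ is separable, by the Hewitt--Marczewski--Pondiczery theorem. The
stems of each condition outside $I$ are given by some point of a countable dense
set. Hence $Q$ is $\sigma$-centered in $V^{\delta}$.

Work in $V^{\delta}$. Let $q_{0}\in Q$ force that each $\dot{S}_{i}$ is cofinal
in $\eta_{i}$ and that \eqref{eq:separated} holds. Cover the conditions below
$q_{0}$ by centered sets $Q_{l}$, $l<\omega$, of such conditions, and let
\begin{equation*}
S_{i,l}=\{\beta<\eta_{i}:\text{some }q\in Q_{l}\text{ forces }
\beta\in\dot{S}_{i}\}.
\end{equation*}
For each $i$, choose $\gamma_{i}<\eta_{i}$ above all those sets $S_{i,l}$ that
are bounded in $\eta_{i}$. There are $q\leq q_{0}$ and ordinals
$\beta_{i}>\gamma_{i}$ such that $q$ forces $\beta_{i}\in\dot{S}_{i}$ for every
$i<m$. Fix $l$ with $q\in Q_{l}$. Then every $S_{i,l}$ is cofinal in $\eta_{i}$.

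Each set $\bigcup_{\beta\in S_{i,l}}B_{\beta}^{i}$ is therefore large for the
$i$-th family. It belongs to $V^{\delta}$, and hence to $\mathcal{U}$. So there
are an integer $k\geq n$ and ordinals $\beta_{i}'\in S_{i,l}$ with
$k\in B_{\beta_{i}'}^{i}$ for all $i<m$. Since $Q_{l}$ is centered, one condition
below $q_{0}$ forces $\beta_{i}'\in\dot{S}_{i}$ for all $i<m$. It forces the
negation of \eqref{eq:separated}, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:extend}
If $\mathcal{V}$ is a free ultrafilter and $\delta_{0}\leq\delta<\theta^{+}$,
then $\mathcal{L}_{\delta}(\mathcal{V})$ is included in a reflecting
ultrafilter.
\end{lemma}

\begin{proof}
Let $\mathcal{U}_{\delta}=\mathcal{V}$. For $\delta<\varepsilon\leq\theta^{+}$,
choose recursively in $V[G]$ a free ultrafilter
\begin{equation*}
\mathcal{U}_{\varepsilon}\supset\bigcup_{\delta\leq\gamma<\varepsilon}
\mathcal{L}_{\gamma}(\mathcal{U}_{\gamma}).
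\end{equation*}
By Lemma \ref{lem:luzin}, this is possible as long as the collections
$\mathcal{L}_{\gamma}(\mathcal{U}_{\gamma})$ increase with $\gamma$. To see that
they do, let $\delta\leq\gamma<\varepsilon<\theta^{+}$. A family that tends to
$\mathcal{U}_{\gamma}$ in $V^{\gamma}$ belongs to $V^{\varepsilon}$, and all of
its large sets are in $\mathcal{U}_{\varepsilon}$. Thus it tends to
$\mathcal{U}_{\varepsilon}$ in $V^{\varepsilon}$.

Let $\mathcal{U}=\mathcal{U}_{\theta^{+}}$, and let
$\delta\leq\gamma<\theta^{+}$. By \eqref{eq:trace},
$\mathcal{U}_{\gamma}\cap V^{\gamma}\subset\mathcal{U}$, so the two ultrafilters
have the same trace on $V^{\gamma}$. Hence
\begin{equation*}
\mathcal{L}_{\gamma}(\mathcal{U})=\mathcal{L}_{\gamma}(\mathcal{U}_{\gamma})
\subset\mathcal{U}.
\end{equation*}
In other words, every family that tends to $\mathcal{U}$ in $V^{\gamma}$ tends
to $\mathcal{U}$. By Lemma \ref{lem:reflection}, $\mathcal{U}$ is reflecting.
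\end{proof}

\begin{proof}[Proof of Theorem \ref{th:model}]
Lemmas \ref{lem:P1P3} and \ref{lem:interpolation} give (P1), (P2) and (P3) in
$V[G]$. Let a $\theta^{+}$-family $\mathbf{B}$ tend to a free ultrafilter
$\mathcal{V}$. By Lemma \ref{lem:reflection}, for almost every $\delta$, all sets
that are large for $\mathbf{B}\rs\delta$ belong to
$\mathcal{L}_{\delta}(\mathcal{V})$. If moreover $\delta\geq\delta_{0}$, Lemma
\ref{lem:extend} gives a reflecting ultrafilter containing all of them. This is
(P4).
\end{proof}

The proof of Theorem \ref{th:main} is now complete. The continuum of $V[G]$ is
$\aleph_{\omega+2}$: there are only $\lambda$ codes, while (P1) gives
$2^{\aleph_{0}}\geq\theta^{\aleph_{0}}\geq\lambda$.

\section{Further consequences}

We collect some consequences for the three kinds of properties studied in
\cite{mynard}. Principles (P1)--(P4) are assumed throughout this section.

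\subsection{Global properties}

Theorem \ref{th:two} shows that the bound $2$ survives when compactness is
weakened to countable compactness.

\begin{corollary}
\begin{enumerate}
\item Every regular countably compact sequential space has sequential order at
most $2$.

\item In a regular space of countable tightness, every sequentially compact
subspace is closed.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) A countably compact Hausdorff sequential space is sequentially compact
\cite[Theorem 3.10.31]{Eng} and countably tight, so Theorem \ref{th:two}
applies.

(2) Let $A$ be sequentially compact and let $x\in\cl A$. Theorem \ref{th:two},
applied in the subspace $A\cup\{x\}$, gives $x\in\seq(\seq A)$. But $\seq A=A$,
because limits are unique.
\end{proof}

\subsection{Local properties and products}

By Malykhin's theorem \cite{malykhin}, finite products of compact Hausdorff
spaces of countable tightness are countably tight. The same then holds for
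countable products, since a basic open set depends on finitely many
coordinates. Corollary \ref{cor:char} now shows that the failure of the
Fr\'{e}chet property in Simon's example \cite{simon} is the worst that can
happen.

\begin{corollary}
Every countable product of compact Hausdorff spaces of countable tightness, and
in particular of compact Hausdorff Fr\'{e}chet spaces, is sequential of order at
most $2$.
\end{corollary}

Given classes $\mathbb{J}$ and $\mathbb{D}$ of filters, a space is
\emph{$(\mathbb{J}/\mathbb{D})$-accessible} \cite{dolecki}, \cite{mynard} if each
adherent point of a filter $\mathcal{J}\in\mathbb{J}$ is a limit of a filter in
$\mathbb{D}$ that meshes\footnote{Two filters \emph{mesh} if each member of one
meets each member of the other.} with $\mathcal{J}$. Let $\mathbb{F}_{\omega}$ be
the class of countably based filters and $\mathbb{E}$ the class of sequences. The
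$(\mathbb{F}_{\omega}/\mathbb{E})$-accessible spaces are the strongly
Fr\'{e}chet ones. Let $\mathbb{E}_{2}$ be the class of \emph{contours}
$\bigcup_{n}\bigcap_{m\geq n}\mathcal{E}_{m}$, where
$\mathcal{E}_{m}\in\mathbb{E}$. The contour of the sequences provided by Theorem
\ref{th:two} converges to $x$ and is finer than $\mathcal{H}$. This gives:

\begin{corollary}
A compact Hausdorff space is countably tight if and only if it is
$(\mathbb{F}_{\omega}/\mathbb{E}_{2})$-accessible.
\end{corollary}

The converse implication holds because every filter in $\mathbb{E}_{2}$ has a
countable member.

\subsection{Quotient maps}

For a continuous surjection $f:Z\rightarrow X$ and $A\subset X$, let
$f^{\sharp}A=f(\cl f^{-1}(A))$. The map is \emph{hereditarily quotient} exactly
when $\cl A=f^{\sharp}A$ for every $A$. Every quotient map onto a Hausdorff
Fr\'{e}chet space has this property. For compact ranges of countable tightness,
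one more step suffices.

\begin{corollary}
If $f:Z\rightarrow X$ is a quotient map onto a compact Hausdorff space of
countable tightness, then $\cl A=f^{\sharp}(f^{\sharp}A)$ for every
$A\subset X$.
\end{corollary}

\begin{proof}
We have $A\subset f^{\sharp}A\subset\cl A$. By Corollary \ref{cor:char}, it is
enough to show that $\seq A\subset f^{\sharp}A$. Let $E\subset A$ be the range of
a sequence converging to a point $x\notin A$. Then $\cl E=E\cup\{x\}$, so $E$ is
not closed, and neither is $f^{-1}(E)$. Any point of
$\cl f^{-1}(E)\setminus f^{-1}(E)$ is mapped to $x$.
\end{proof}

\end{document}
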